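# On the derivation of the Lifshitz–Slyozov system from the Cahn–Hilliard equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Cahn–Hilliard equation for a dilute family of droplets in a supersaturated background. The width of the interfaces and the volume fraction tend to zero at the same rate, and there is no upper bound on the number of droplets. For well-prepared data whose droplets do not concentrate, we prove convergence to the Lifshitz–Slyozov system of Ostwald ripening. The convergence holds on every bounded time interval, through all extinctions of droplets. The main step is a separate energy identity for each droplet, obtained by cutting space along suitably chosen corridors.

## 1. Introduction

Let $\varepsilon>0$ and $W(c)=\frac12c^2(1-c)^2$. Let $c_0$ be a smooth function on $\mathbb R^3$, periodic with an arbitrary period $L=L_\varepsilon$. The Cahn–Hilliard problem
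$$\partial_tc=\Delta u,\qquad c(0)=c_0,\tag{1}$$
$$u=-\varepsilon\Delta c+\varepsilon^{-1}W'(c),\tag{2}$$
has a unique global smooth periodic solution. Its energy density is $e=\frac\varepsilon2|\nabla c|^2+\varepsilon^{-1}W(c)$, and the surface tension is $\sigma=\int_0^1\sqrt{2W}=\frac16$. We consider data that describe droplets of the phase $c=1$, with radii of order one and number density of order $\varepsilon$, and we let $\varepsilon\to0$. In this regime the droplets and the background carry comparable masses.

This is the situation of the theory of Lifshitz and Slyozov [LS] and Wagner [Wa]. It predicts that a droplet of volume $v$ and radius $r(v)=(3v/4\pi)^{1/3}$ responds to a mean field $U$ according to
$$\dot v=4\pi\big(r(v)U-2\sigma\big)\quad\text{while }v>0,\qquad v=0\quad\text{afterwards}.\tag{3}$$

The link between (1)–(2) and (3) has been studied in two separate steps.

The first step leads to the Mullins–Sekerka problem. It was found by Pego [Pe] and proved in [ABC] as long as the limit interface is smooth. A global varifold limit is constructed in [Ch], and a conditional convergence result is given in [Le]. Weak–strong uniqueness for the solutions of [HS] is proved in [FHLS], again up to the first singularity.

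The second step starts from sharp interfaces. Niethammer [Ni], Niethammer and Otto [NO], and Niethammer and Velázquez [NV] homogenize models in which the droplets are constrained to be balls. Deformations and the motion of the centers are taken into account in [AF, AFK].

These steps cannot be composed, since every extinction of a droplet is a singularity and the extinction times typically become dense in the limit. To our knowledge, the Lifshitz–Slyozov system has not been derived from the Cahn–Hilliard equation. We give such a derivation here.

We now state the assumptions. Fix a small $\gamma>0$ and set
$$\ell=\varepsilon^{-1/3},\qquad \lambda=\varepsilon^{-\gamma},\qquad \rho=\lambda\ell,\qquad N=\lambda^3=\varepsilon\rho^3 .$$
Thus $\ell$ is the typical distance between droplets, and a ball of radius $\rho$ contains about $N$ of them. The macroscopic variable is $X=\sqrt\varepsilon\,x$.

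The droplets have centers $x_i$, radii $r_i\in[0,r_*]$ and volumes $v_i$. These depend on $\varepsilon$, while $r_*$ and $U_0\in\mathbb R$ are fixed. First, the droplets are separated and do not concentrate:
$$|x_i-x_j|\ge 2\ell/\lambda\quad(i\ne j),\qquad \sup_x\#\{i: x_i\in B(x,\rho)\}\le CN.\tag{A1}$$
Second, with $X_i=\sqrt\varepsilon\,x_i$,
$$\sqrt\varepsilon\sum_i\delta_{(X_i,v_i)}\to f_0\quad\text{vaguely on }\mathbb R^3\times[0,\infty).\tag{A2}$$
Third, the droplets are well prepared in energy:
$$\sup_i\Big(\int_{B(x_i,r_*)}|c_0-\mathbf 1_{B(x_i,r_i)}|^2+\Big|\int_{B(x_i,r_*)}e(0)-4\pi\sigma r_i^2\Big|\Big)\to0.\tag{A3}$$
Finally, there is a set $\mathcal Z$ of defects, disjoint from the balls $B(x_i,\ell/\lambda)$, such that
$$c_0=\varepsilon U_0\ \text{ outside }\mathcal Z\cup\bigcup_iB(x_i,r_*),\qquad \sup_x\int_{\mathcal Z\cap B(x,\rho)}(1+e(0))=o(N).\tag{A4}$$

By (A1), the $X$-marginal of $f_0$ has a bounded density. Let $\mathcal V[v,U](t)$ denote the solution of (3) starting from $v$. A *solution of the Lifshitz–Slyozov system* is a continuous function $U(t,X)$, bounded on each $[0,T]\times\mathbb R^3$, such that $U(0,\cdot)=U_0$ and, in the sense of distributions,
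$$\partial_t(U+m)=\Delta_XU,\qquad m(t,dX)=\int\mathcal V[v,U(\cdot,X)](t)\,f_0(dX,dv).\tag{4}$$
The size distribution $f_t$ is the image of $f_0$ under (3).

**Theorem 1.** *There is an absolute constant $\gamma_0>0$ with the following property. Let $0<\gamma\le\gamma_0$ and assume (A1)–(A4). Then (4) has a unique solution $U$. Let $r_i(t)=r(\mathcal V[v_i,U(\cdot,X_i)](t))$ and $B_i=B(x_i,\ell/(4\lambda))$. For all $T,\Lambda>0$, as $\varepsilon\to0$:*

1. $\displaystyle\sup_{t\le T}\ \sup_{|X_i|\le\Lambda}\int_{B_i}\big|c(t)-\mathbf 1_{B(x_i,r_i(t))}\big|^2\to0$;
2. $\displaystyle\sup_{t\le T}\ \sup_x\frac1N\int_{B(x,\rho)\setminus\bigcup_iB_i}c(t)^2\to0$;
3. $u(t,X/\sqrt\varepsilon)\to U(t,X)$ *in* $L^2(0,T;L^2_{loc}(\mathbb R^3))$.

If $f_0=dX\otimes f(dv)$, uniqueness shows that $U$ does not depend on $X$. Then (4) is the classical system
$$\partial_tf_t+\partial_v\big(4\pi(r(v)U-2\sigma)f_t\big)=0\quad(v>0),\qquad U(t)+\int v\,f_t(dv)=\text{const}.$$

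The period may be smaller or much larger than the screening length $\varepsilon^{-1/2}$. No regularity of the size distribution is required, no rate is required in (A2)–(A4), and nothing is assumed at positive times. The theorem does not address $T\to\infty$. It also does not cover the regime where the interface width is much smaller than the volume fraction.

### 1.1. Outline of the proof

The central idea comes from Hillairet's work on the Stokes problem in a perforated domain [Hi]. There the holes are grouped in mesoscopic packs under a non-concentration assumption. A pigeonhole argument places the cuts between packs in corridors that carry little of the empirical measure, and the holes in the corridors are discarded.

We apply this selection to a measure that records the energy and the dissipation *over the whole time interval*. The aim is to prevent droplets from exchanging interfacial energy. This is needed because the stability estimate for a droplet degenerates at its extinction. With only a global energy inequality, errors could be amplified at each successive extinction.

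The energy flux through a cut is $\varepsilon\,\partial_tc\,\nabla c$, which the dissipation does not control. The pigeonhole argument gives a corridor where dissipation and interfacial energy are about $\ell^{-1}$. To make the flux negligible, the interfacial energy must be much smaller than $\ell^{-2}$. We obtain this improvement from two facts. An interface needs mass to balance its surface tension, and bringing mass into the corridor costs dissipation.

Each droplet then satisfies its own energy identity, in which the work of the mean field is a Young integral. We identify its limit by splitting the dissipation into a velocity part and a slope part, as in [SS, Le, HS]. The distinction between times of large dissipation and times where the interface is a graph is taken from [FHLS].

### 1.2. Notations

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $\varepsilon$, of time and of the points or droplets considered. We write $A\preceq B$ if $A\lesssim\lambda^kB$ with an *absolute* exponent $k$. Only finitely many such exponents occur. We choose $\gamma_0\le\frac13$ so small that every bound $A\preceq\ell^{-\kappa}$ below, with $\kappa>0$, implies $A\to0$. Throughout, $\varepsilon$ is small enough, and
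$$b=\lambda^4,\qquad h_0=\ell^{-3/4}.$$

Let $\eta_h\ge0$ be a standard radial mollifier supported in $B(0,h)$. Fix a smooth nonincreasing $\varphi$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Fix a smooth nondecreasing $g$, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac34,\infty)$. Set
$$\chi=\mathbf 1_{\{c>1/2\}},\qquad p=e\,\mathbf 1_{\{1/12<c<11/12\}},\qquad \Phi=3c^2-2c^3,\qquad g_h=g(\eta_h*c),\qquad \bar g=g_{h_0}.$$
Since $c=\Phi+W'(c)$, we have
$$c=\Phi+\varepsilon u+\varepsilon^2\Delta c.\tag{5}$$
Moreover,
$$|c-\chi|^2+|c-g(c)|^2+|\Phi-\chi|\lesssim\varepsilon e,\qquad|\nabla g(c)|\lesssim p.\tag{6}$$

We set $\dot H^1=\{w\in L^6(\mathbb R^3):\nabla w\in L^2\}$. The capacity $\operatorname{cap}\Sigma$ of a compact set is the infimum of $\int|\nabla\phi|^2$ over $\phi\in C_c^\infty$ equal to $1$ near $\Sigma$. Finally, $[V]_{s,t}$ is the $\frac32$-variation seminorm of $V$ on $[s,t]$.

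### 1.3. Outline of the paper

Section 2 contains local estimates for diffuse and sharp interfaces. Section 3 sets up a continuity argument and constructs the mean field. The corridors and the local energy identities are obtained in Section 4, and the limit is taken in Section 5. Section 6 gives examples. Two appendices collect auxiliary results.

## 2. Analysis of the interfaces

### 2.1. Diffuse interfaces

The first lemma compares the mass of the droplets with a quantity that is differentiable in time. It is a local interpolation between energy and dissipation, in the spirit of [KO].

**Lemma 2.** *Let $\Omega$ be bounded and measurable, let $\Omega^h$ be its $h$-neighborhood, and set $P_h=\int_{\Omega^h}(p+\frac\varepsilon he)$. For every smooth $F$,*
$$\int_\Omega|g_h-\chi|\lesssim hP_h,\qquad \int_\Omega|\partial_tg_h|\lesssim\Big(\frac{P_h}h\Big)^{1/2}\Big(\|\nabla(u-F)\|_{L^2(\Omega^h)}+\|c\|_{L^2(\Omega^h)}\|\nabla F\|_{L^\infty(\Omega^h)}\Big).$$

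*Proof.* We have $\int_\Omega|\eta_h*g(c)-g(c)|\le h\int_{\Omega^h}|\nabla g(c)|$. With (6), this gives $\int_\Omega|\eta_h*c-\chi|^2\lesssim hP_h$. The first bound follows from $|g(s)-\chi|\lesssim|s-\chi|^2$.

The set $\Omega\cap\{g'(\eta_h*c)\ne0\}$ has measure $\lesssim\min(hP_h,\|c\|^2_{L^2(\Omega^h)})$. Since $\partial_tg_h=g'(\eta_h*c)\sum_j\partial_j\eta_h*\partial_ju$, the second bound follows from Hölder's inequality. ∎

The next lemma shows that, at some scale, the surface tension is balanced by a force acting on the phase $\{\chi=1\}$. The discrepancy $\xi=\frac\varepsilon2|\nabla c|^2-\varepsilon^{-1}W(c)$ is treated as in [Ch].

**Lemma 3.** *Let smooth functions $c,u$ satisfy (2) in $B=B(y,b)$. Assume that*
$$\tfrac1{12}<c(y)<\tfrac{11}{12},\qquad\int_Be\lesssim N,\qquad\|u\|_{L^6(B)}+\|\nabla u\|_{L^2(B)}\le\ell^{5/4}.$$
*Then there is a ball $B'=B(y,s)\subset B$ such that*
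$$\int_{B'}e\preceq\int_{B'}\chi|u|+\int_{B'}\chi\int_{B'}|\nabla u|^2 .$$

*Proof.* **First step: the scale $\varepsilon$.** For $z\in B(y,b/2)$, the function $\tilde c(x)=c(z+\varepsilon x)$ solves $-\Delta\tilde c+W'(\tilde c)=\tilde f$, where $\|\tilde f\|_{L^6}\le\varepsilon^{1/2}\|u\|_{L^6}\le\ell^{-1/4}$.

Test this equation with $\tilde c$ times the fourth power of a cutoff. Since $W'(s)s\ge s^4-C$, we obtain a universal $H^1$ bound on unit balls. Elliptic regularity then gives universal interior bounds in $H^2$ and in $W^{2,6}$.

Every $C^1_{loc}$ limit of such functions is a bounded entire solution of $\Delta\tilde c=W'(\tilde c)$. It therefore satisfies Modica's inequality $\frac12|\nabla\tilde c|^2\le W(\tilde c)$ [Mo1]. Hence $\varepsilon|\nabla c|\lesssim1$ and $\varepsilon\xi\le o(1)$ on $B(y,b/2)$. In particular $\int_{B(y,\varepsilon)}e\gtrsim\varepsilon^2$.

**Second step: choice of the radius.** Let $\varphi_s=\varphi(|\cdot-y|/s)$ and $F(s)=\int\varphi_se$. Choose $s$ maximizing $s^{\gamma-2}F(s)$ on $[\lambda\varepsilon,b]$, and write $F=F(s)$.

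Comparison with $\lambda\varepsilon$ gives $s^{2-\gamma}\lesssim\lambda^3F\lesssim\lambda^6$. Consequently
$$s\le b/2,\qquad s^2\preceq F,\qquad\int_{B'}e\le F(2s)\le4F,\qquad sF'(s)\le(2-\gamma)F.$$
By (6), we also have
$$\int_{B'}|c-\chi|\,(|u|+s|\nabla u|)\lesssim(\varepsilon F)^{1/2}s\,\ell^{5/4}=o(F).\tag{7}$$

**Third step: the discrepancy.** Let $\theta=\gamma/8$. Where $\operatorname{dist}(c,\{0,1\})>\theta$, the first step gives $\xi\le o(1)e$.

Let $\psi$ be the continuous function with $\psi(c)=c$ on $[-\theta,\theta]$ and $\psi(c)=c-1$ on $[1-\theta,1+\theta]$ that is affine between these intervals and constant beyond them. Then $W'\psi\ge0$, $\psi'\ge-4\theta$ and $|\psi(c)|\le|c-\chi|$. Test (2) with $\varphi_s\psi(c)$. The cutoff term is $O(\varepsilon F/s)=o(F)$, so (7) yields
$$\int_{\{\operatorname{dist}(c,\{0,1\})\le\theta\}}\varphi_s\,\varepsilon|\nabla c|^2\le8\theta F+o(F).$$
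Thus $\int\varphi_s\xi\le\frac\gamma2F+o(F)$.

**Fourth step: the Pohozaev identity.** The tensor $\mathbb S=eI-\varepsilon\nabla c\otimes\nabla c$ satisfies
$$\operatorname{div}\mathbb S=u\nabla c,\qquad\operatorname{tr}\mathbb S=2e-\xi,\qquad\mathbb S\le eI.$$
Testing with $Y=\varphi_s\,(x-y)$ gives
$$\gamma F\le2F-sF'\le\int\varphi_s\xi+\int c\operatorname{div}(uY).$$
By (7) and the third step, $F\lesssim\int_{B'}\chi(|u|+s|\nabla u|)$. We conclude by the Cauchy–Schwarz inequality and $s^2\preceq F$. ∎

### 2.2. Sharp interfaces

We use the following result, which is the case $n=3$, $p=2>n/2$ of the main theorem of [To].

**Theorem 4** (Tonegawa). *Let a sequence of smooth solutions of (2), with $\varepsilon\to0$, have $\int e$, $\|c\|_{L^\infty}$ and $\|u\|_{H^1}$ locally bounded. Along a subsequence, $c\to\mathbf 1_E$ in $L^2_{loc}$, the chemical potentials converge weakly in $H^1_{loc}$ to some $u$, and $e\,dx\rightharpoonup\mu$. The measure $\mu/\sigma$ is the weight of an integral $2$-varifold, and*
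$$\int\operatorname{div}_\mu Y\,d\mu=\int_E\operatorname{div}(uY)\qquad\text{for all }Y\in C^1_c.\tag{8}$$

The local bound on $c$ follows from the bound on $u$, by the first step of Lemma 3. The Modica–Mortola inequality [Mo2] gives $\mu\ge\sigma|D\mathbf 1_E|$.

**Proposition 5.** *Let $\mu/\sigma$ be the weight of an integral $2$-varifold in $\mathbb R^3$, with $\mu\ge\sigma|D\mathbf 1_E|$ and $|E|<\infty$. Assume (8) with $u=U+w$, where $U\in\mathbb R$ and $w\in\dot H^1$. Assume that $\mu(\mathbb R^3)+|U|\le K$, and set $D=\|\nabla w\|_2^2$ and $\Sigma=\operatorname{supp}\mu$. Then $\Sigma$ is compact and*
$$\operatorname{cap}\Sigma\le C_K(1+D)^{3/5}.\tag{9}$$
*If moreover $r=r(|E|)\ge1/K$, then, with $q=U-2\sigma/r$ and $\delta=\mu(\mathbb R^3)-4\pi\sigma r^2\ge0$,*
$$q^2\operatorname{cap}\Sigma\le D+C_K\delta.\tag{10}$$

*Proof.* The density estimates follow [Sc]. Let $F(s)=\int\varphi(|x-y|/s)\,d\mu$. With the vector field used in Lemma 3, (8) gives
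$$(s^{-2}F)'\ge-C-Cs^{-1/2}\omega(y,s),\qquad\omega(y,s)=\|w\|_{L^6(B(y,s))}+\|\nabla w\|_{L^2(B(y,s))}.$$
Integrating from $s$ to $1$, we find that $\mu(B(y,s))\lesssim(1+\sqrt D)s^2$ for all balls. Integrating from $0$ to $s$ and using integrality, we find
$$1\lesssim s^{-2}F(s)+s+s^{1/2}\omega(y,s).\tag{11}$$
This holds for $\mu$-almost every $y$, hence on $\Sigma$ by continuity.

For $s\le s_0(K)$, (11) shows that an $s$-separated subset of $\Sigma$ has at most $C(s^{-2}+sD+s^3D^3)$ points. So $\Sigma$ is compact and
$$\operatorname{cap}\Sigma\lesssim s^{-1}+s^2D+s^4D^3.$$
The choice $s=s_0(1+D)^{-3/5}$ gives (9).

By (9), inequality (10) holds when $D\ge D_0(K)$. It also holds when $D\le D_0$ and $\delta$ is bounded from below. It remains to treat the case where $D\le D_0$ and $\delta$ is small.

The upper density bound gives the trace inequality $\int|\phi|\,d\mu\lesssim\int|\nabla\phi|$ [MZ]. Applied to fourth powers, it gives $\|\phi\|_{L^4(\mu)}\lesssim\|\nabla\phi\|_2$. By (8), the mean curvature is therefore bounded in $L^4(\mu)$.

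Consider a sequence with $\delta\to0$. After translations, $E$ converges in $L^1$ to a ball [FMP]. Hence $\mu/\sigma$ converges to the area measure of its boundary, and the supports converge by (11). Allard's theorem [Al] gives $C^1$ convergence with multiplicity one.

Thus, for small $\delta$ and with the origin at the barycenter of $E$,
$$\Sigma=\partial E=\{R(\vartheta)\vartheta:\vartheta\in\mathbb S^2\},\qquad\mu=\sigma\mathcal H^2|_\Sigma,$$
with $\|R-r\|_{C^1}$ small. Fuglede's inequality [Fu] gives $\|R-r\|^2_{H^1}\lesssim\delta$. The volume constraint then gives $\int(R-r)=O(\delta)$.

The test function $\min(1,R(x/|x|)/|x|)$ yields
$$\operatorname{cap}\Sigma\le\int_{\mathbb S^2}\Big(R+\frac{|\nabla R|^2}R\Big)\le4\pi r+C\delta.$$
Next, use (8) with a field equal to $Y=x/|x|^3$ near $\Sigma$. Denoting by $\mathbf n$ the outer normal, we get
$$4\pi U-\int_{E^c}\nabla w\cdot Y=\sigma\int_\Sigma\frac{3(\mathbf n\cdot x/|x|)^2-1}{|x|^3}=\frac{8\pi\sigma}r+O(\delta).$$
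Also $\int_{E^c}|Y|^2=4\pi/r+O(\delta)$. Expanding $\int_{E^c}|\nabla w-qrY|^2\ge0$ gives $D\ge4\pi rq^2-C\delta$. This proves (10). ∎

## 3. Proof of Theorem 1 – Plan of the proof

Fix $T>0$ and consider
$$K(t)=\sup_x\frac1N\Big(\int_{B(x,\rho)}(e+c^2)(t)+\int_0^t\!\!\int_{B(x,\rho)}|\nabla u|^2\Big).$$
This function is continuous by periodicity, and $K(0)$ is bounded by (A1), (A3) and (A4). Fix a large constant $K_*$, and let $T_\varepsilon\le T$ be maximal such that $K\le K_*$ on $[0,T_\varepsilon]$.

We work on $[0,T_\varepsilon]$, and constants may depend on $K_*$. We shall describe the solution on this interval up to $o(1)$. The description gives a bound on $K$ that does not depend on $K_*$, and so shows that $T_\varepsilon=T$.

We begin with the mean field. Define $\tilde U$ and $w$ by
$$\varepsilon\partial_t\tilde U-\Delta\tilde U=-\eta_\rho*\partial_t\bar g,\qquad\tilde U(0)=U_0,\qquad w=u-\tilde U.\tag{12}$$
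We extend $\tilde U$ by $U_0$ to negative times. For functions extended by zero to negative times, we set
$$\|f\|_*=\sup_x\Big(\int_{-\infty}^{T_\varepsilon}\sup_{B(x,\rho)}|f(t)|^2\,dt\Big)^{1/2}.$$
This norm is invariant under spatial translations and does not increase under delays in time.

**Proposition 6.** *We have*
$$\sup_x\|\tilde U(\cdot,x)\|_{H^{3/5}(-T,T_\varepsilon)}\lesssim1,\qquad\|\nabla\tilde U\|_*\lesssim\sqrt\varepsilon,\tag{13}$$
$$\|\partial_t\tilde U\|_*+\|\nabla\partial_t\tilde U\|_*+\varepsilon^{-1}\|\Delta\tilde U\|_*\preceq\ell^{3/8},\tag{14}$$
$$\sup_x\int_0^{T_\varepsilon}\!\!\int_{B(x,\rho)}\big(|\nabla w|^2+\ell^{-15/8}w^2\big)\preceq1.\tag{15}$$

By Appendix A, (13) bounds $\tilde U(\cdot,x)$ in $C^{1/10}$ and in $\frac53$-variation.

*Proof.* **First step: proof of (13).** Set $M^h=\varepsilon^{-1}\eta_\rho*(g_h-g_h(0))$ and $M=M^{h_0}$. For $h_0\le h\le\rho$, Lemma 2 gives
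$$|M^h-M|\lesssim h,\qquad\|\partial_tM^h\|_*\lesssim h^{-1/2}.$$
Taking $h=\max(h_0,s^{2/3})$, we obtain
$$\|M-M(\cdot-s)\|_*\lesssim s^{2/3},\qquad0<s\le2T.\tag{16}$$

Let $H_s=\exp(s\Delta/\varepsilon)$. Then $\tilde U=U_0-\mathcal TM$, where, for $f$ vanishing at $t\le0$,
$$\mathcal Tf=\int_0^TH_s\partial_tf(\cdot-s)\,ds=H_Tf+\int_0^T\partial_sH_s\big(f(\cdot-s)-f\big)\,ds.$$
Write $\omega(s)=\|f-f(\cdot-s)\|_*$. The $L^1$ bounds on the heat kernel give
$$\|\mathcal Tf\|_*\lesssim\omega(T)+\int_0^T\frac{\omega(s)}s\,ds,\qquad\varepsilon^{-1/2}\|\nabla\mathcal Tf\|_*\lesssim\omega(T)+\int_0^T\frac{\omega(s)}{s^{3/2}}\,ds.\tag{17}$$
With $f=M$, this bounds $\tilde U-U_0$ and its gradient.

For $f=M-M(\cdot-\tau)$ we have $\omega(s)\lesssim\min(s,\tau)^{2/3}$. Hence
$$\|\tilde U-\tilde U(\cdot-\tau)\|_*\lesssim\tau^{2/3}\log(4T/\tau),$$
which bounds the $H^{3/5}$ norm.

**Second step: proof of (14).** Splitting the integral at $s=\varepsilon$, we have
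$$\Big\|\int_0^T\varepsilon^{-1}\Delta H_sf(\cdot-s)\,ds\Big\|_*\preceq\|f\|_*+\|\Delta f\|_*.\tag{18}$$
The function $\partial_tM$ and its spatial derivatives have norm $\lesssim h_0^{-1/2}=\ell^{3/8}$. So (14) follows from (18) and (12).

**Third step: proof of (15).** The bound on $\nabla w$ follows from (13). Set $z=c-\bar g-\varepsilon\tilde U$. By (5) and (12),
$$z=\varepsilon w+(\Phi-\bar g)+\varepsilon^2\Delta c,\qquad\partial_tz=\Delta w-(\partial_t\bar g-\eta_\rho*\partial_t\bar g).\tag{19}$$

Let $\rho'=\ell^{15/16}$. By Newton's theorem, $\eta_{\rho'}-\eta_{\rho'}*\eta_\rho=\Delta\Gamma$, where $\Gamma$ is supported in $B(0,2\rho)$ and $|\Gamma|\lesssim1/\rho'$. Define
$$y=\varepsilon^{-1}\eta_{\rho'}*z,\qquad f_1=\varepsilon^{-1}\eta_{\rho'}*(\bar g-\Phi)-\varepsilon\Delta\eta_{\rho'}*c,\qquad f_2=\Gamma*\partial_t\bar g.$$
Then
$$\eta_{\rho'}*w=y+f_1,\qquad\partial_ty-\varepsilon^{-1}\Delta y=\varepsilon^{-1}\Delta(f_1-f_2).$$

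Lemma 2 and (6) give
$$|f_1|\preceq(\ell/\rho')^3h_0=\ell^{-9/16},\qquad\|f_2\|_*\preceq h_0^{-1/2}/\rho'=\ell^{-9/16},$$
and the same bounds hold for their Laplacians.

In each ball of radius $\rho$, the function $c_0-\chi(0)-\varepsilon U_0$ is supported in a set of measure $\lesssim N$. Its $L^1$ norm is therefore $\preceq\varepsilon^{1/2}\le h_0$. Hence $|y(0)|\preceq\ell^{-9/16}$ as well.

By (18), $\|\eta_{\rho'}*w\|_*\preceq\ell^{-9/16}$. On $(0,T_\varepsilon)\times B(x,\rho)$ we conclude that
$$\|w\|_{L^2}\le\|w-\eta_{\rho'}*w\|_{L^2}+\|\eta_{\rho'}*w\|_{L^2}\preceq\rho'+\ell^{3/2-9/16}=2\ell^{15/16}.\qquad∎$$

## 4. Proof of Theorem 1 – Computations for fixed $\varepsilon$

### 4.1. Choice of the corridors

Given a sphere $\partial B(x_0,R)$, we write $S_d=\{x:\,||x-x_0|-R|<d\}$. Double integrals are taken over $t\in(0,T_\varepsilon)$.

**Proposition 7.** *For every $x_0$ and every $R_0\in[\ell/(4\lambda),\rho]$, there is $R\in[2R_0,3R_0]$ such that*
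$$\iint_{S_b}\big(|\nabla u|^2+|\nabla w|^2+\ell^{-15/8}w^2\big)\preceq\ell^{-1},\tag{20}$$
$$\sup_t\int_{S_b}\chi\preceq\ell^{-2/3},\tag{21}$$
$$\iint_{S_b}p\preceq\ell^{-43/21}.\tag{22}$$

*Proof.* **First step: selection.** Let $\varpi$ be the measure on $B(x_0,4R_0)$ with density
$$(e+\chi)(0)+\int_0^{T_\varepsilon}\big(e+|\nabla u|^2+|\nabla w|^2+\ell^{-15/8}w^2\big)\,dt.$$
Its mass is $\preceq1$. Lemma 12 provides $R$ such that
$$\varpi(S_d)\preceq d/\ell\qquad\text{for all }0<d\le R_0.\tag{23}$$
This gives (20).

Let $S^*=S_{\lambda^6}$. Lemma 2 with $h=\ell^{-2/3}$ gives
$$\sup_t\int_{S_{\lambda^6-1}}\chi\lesssim\varpi(S^*)+hN+h^{-1/2}\varpi(S^*)\preceq\ell^{-2/3},\tag{24}$$
and hence (21).

Let $(w)_{y,d}$ denote the average of $w$ over $B(y,d)$, and set
$$G(t)=\|\nabla u\|_{L^2(S^*)}+\sup_{y\in S^*}|(w)_{y,b}|.$$
For $y\in S^*$, Poincaré's inequality gives
$$|(w)_{y,d/2}-(w)_{y,d}|\lesssim d^{-1/2}\|\nabla w\|_{L^2(S_{\lambda^6+d})}.$$
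Sum over $d=2^jb\le R_0/2$ using (23), and bound the last average by (15). We obtain
$$\int_0^{T_\varepsilon}G^2\preceq\ell^{-1}.\tag{25}$$
Since $\tilde U$ is bounded, $|(u)_{y,b}|\lesssim1+G$ for $y\in S^*$.

Now let $S^k=S_{10kb}$ and $a_k=\iint_{S^k}p$, for integers $1\le k\le\lambda+2$. If $a_{k+2}>2a_k$ for all $k\le\lambda$, then $a_1\preceq2^{-\lambda/2}$ and (22) holds. Otherwise, fix $k\le\lambda$ with
$$a:=a_{k+2}\le2a_k,$$
and set $A(t)=\int_{S^{k+2}}p$. By (23), $a+A(0)\preceq\ell^{-1}$.

**Second step: local masses.** Let
$$\mathfrak m=\sup_t\sup_{y\in S^{k+1}}\int_{B(y,b)}\chi.$$
In a ball $B$ of radius $b$ or $2b$, the set $\{c>\frac1{12}\}$ has measure $\lesssim N\ll b^3$. Apply the relative isoperimetric inequality to the level sets of $c$ between $\frac1{12}$ and $\frac12$. The coarea formula gives
$$\Big(\int_B\chi\Big)^{2/3}\lesssim\int_Bp.\tag{26}$$

For $y\in S^{k+1}$, let $n(t)=\int\varphi(|x-y|/2b)\,c$. Replacing $c$ by $\chi$ changes this integral by at most
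$$n_0=Cb^{3/2}(\varepsilon N)^{1/2}\preceq\ell^{-3/2}.$$
So $(n-n_0)_+\lesssim A^{3/2}$ by (26). Also $|\dot n|\preceq G$ by (1). Therefore
$$\frac d{dt}(n-n_0)_+^{4/3}\preceq A^{1/2}G.$$
Integrating and using (25), we obtain
$$\mathfrak m\preceq\ell^{-3/2}+(a/\ell)^{3/8}\preceq\ell^{-3/4}.\tag{27}$$

**Third step: balance of forces.** If $G(t)>\ell$, then $\int_{S^k}p\lesssim N\preceq\ell^{-2}G^2$. If $G(t)\le\ell$, Lemma 3 applies at every point of $S^k$ where $p\ne0$, and we use Besicovitch's covering theorem. In both cases,
$$\int_{S^k}p\preceq\int_{S^{k+1}}\chi|u|+(\mathfrak m+\ell^{-2})G^2.\tag{28}$$

Cover $S^{k+1}$ with bounded overlap by balls $Q_j$ of radius $b$ centered in $S^{k+1}$, and let $m_j=\int_{Q_j}\chi$. By (26) and (24),
$$\sum_jm_j^{2/3}\lesssim A,\qquad\sum_jm_j\preceq\min\big(\mathfrak m^{1/3}A,\ \ell^{-2/3}\big).$$
The Sobolev–Poincaré inequality gives
$$\int_{Q_j}\chi|u|\lesssim m_j(1+G)+m_j^{5/6}\|\nabla u\|_{L^2(Q_j)}.$$
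Summing over $j$, we find
$$\int_{S^{k+1}}\chi|u|\preceq\mathfrak m^{1/3}A+\big(\mathfrak m^{1/3}\ell^{-2/3}+\mathfrak m\big)^{1/2}A^{1/2}G.$$

Insert this in (28), integrate in time and use $a\le2a_k$. The term $\mathfrak m^{1/3}a$ can be absorbed thanks to (27). With Young's inequality and (25), and then (27), we obtain
$$a\preceq\ell^{-3}+\mathfrak m\,\ell^{-1}+\mathfrak m^{1/3}\ell^{-5/3}\preceq\ell^{-13/6}+a^{3/8}\ell^{-11/8}+a^{1/8}\ell^{-43/24}.$$
Thus $a\preceq\ell^{-13/6}+\ell^{-11/5}+\ell^{-43/21}$, which proves (22). ∎

### 4.2. Local energy identities

To a sphere given by Proposition 7 we attach the cutoff $\varphi(|x-x_0|-R)$. We use two families of weights.

- **Droplet weights.** The weight $\zeta_i$ is the cutoff for $x_0=x_i$ and $R_0=\ell/(4\lambda)$. It equals $1$ on $B_i$ and is supported in $B(x_i,\ell/\lambda)$. These supports are disjoint.
- **Remainder weights.** For $x_0\in\mathbb R^3$, the weight $\zeta'_{x_0}$ is the cutoff for $R_0=\rho$, multiplied by $1-\sum_i\zeta_i$. On $B(x_0,\rho)$ we have $\zeta'_{x_0}+\sum_i\zeta_i=1$.

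Let $\zeta$ be any of these weights, and let $x_0$ be its center. It is supported in $B(x_0,4\rho)$. Its first and second derivatives are bounded and supported in at most $CN$ selected shells $S_1$.

Let $\Omega$ be the set $\{\zeta=1\}$ minus the corresponding shells $S_b$. Then $\zeta=1$ on $\Omega^h$ for $h\le b-1$. Define
$$\hat e=\frac\varepsilon2|\nabla c|^2+\frac1{2\varepsilon}\big(c(1-c)-\varepsilon\tilde U\big)^2,\qquad\mathcal A=\int\zeta\hat e,\qquad V=\int_\Omega\bar g,$$
$$\nu(t)=\int_0^t\Big(\int\zeta|\nabla w|^2+N\sup_{B(x_0,4\rho)}|\nabla\tilde U|^2\Big).$$
The second term of $\nu$ contributes $o(1)$, by (13). We have $p\le2\hat e$ and $e\le2\hat e+\varepsilon\tilde U^2$. On balls of fixed radius, $\|\hat e-e\|_{L^1}\to0$.

**Proposition 8.** *Uniformly in the weight and in $0\le s<t\le T_\varepsilon$, we have $V=\int\zeta\chi+o(1)$ and*
$$\mathcal A(t)+\nu(t)=\mathcal A(0)+\int_0^t\tilde U(\cdot,x_0)\,dV+o(1).\tag{29}$$
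*Moreover,*
$$\mathcal A(t)+\nu(t)+(t-s)^{-1/3}[V]_{s,t}\lesssim1+\mathcal A(0).\tag{30}$$

*Proof.* Lemma 2 and (21) give
$$\Big|V-\int\zeta\chi\Big|+\Big|V-\int\zeta\bar g\Big|\preceq\ell^{-2/3}.\tag{31}$$

**First step: the flux.** Since $\partial_te=u\partial_tc+\varepsilon\operatorname{div}(\partial_tc\nabla c)$, we have
$$\frac d{dt}\int\zeta e=\int\zeta u\,\partial_tc+J,\qquad J=\varepsilon\int\nabla u\cdot\nabla(\nabla c\cdot\nabla\zeta).$$
Differentiating (2) gives $-\varepsilon^2\Delta\nabla c+W''(c)\nabla c=\varepsilon\nabla u$. Here $W''\ge\frac12$ outside $(\frac1{12},\frac{11}{12})$, and $W''\ge-\frac12$ everywhere.

Test this equation with $\nabla c$ times the square of a cutoff between $S_1$ and $S_2$. We obtain
$$\int_{S_1}\big(\varepsilon^2|\nabla^2c|^2+|\nabla c|^2\big)\lesssim\int_{S_2}\big(\varepsilon^{-1}p+\varepsilon^2|\nabla u|^2+\varepsilon e\big).$$
By (20) and (22), it follows that
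$$\int_0^{T_\varepsilon}|J|\preceq\ell^{-1/2}\big(\ell^{3-43/21}\big)^{1/2}=\ell^{-1/42}.$$

**Second step: the identity.** Write $u=w+\tilde U$ and $c=\bar g+\varepsilon\tilde U+z$. Then
$$\begin{aligned}\frac d{dt}\int\zeta\Big(e-\tilde Uz-\frac\varepsilon2\tilde U^2\Big)+\int\zeta|\nabla w|^2={}&\int\zeta\tilde U\partial_t\bar g+J-\int w\nabla w\cdot\nabla\zeta\\&+\int\zeta w\Delta\tilde U-\int\zeta z\,\partial_t\tilde U.\end{aligned}$$
The first integrand on the left equals $\zeta\,(\hat e-\tilde U(c^2-\bar g))$, and $\int\zeta|c^2-\bar g|\preceq h_0$.

We estimate the other terms in $L^1(0,T_\varepsilon)$.

- By (20), the term $\int w\nabla w\cdot\nabla\zeta$ is $\preceq\ell^{15/16-1}=\ell^{-1/16}$.
- By (14) and (15), the terms $\int\zeta w\Delta\tilde U$ and $\varepsilon\int\zeta w\,\partial_t\tilde U$ are $\preceq\ell^{-3+3/2+15/16+3/8}=\ell^{-3/16}$.
- The part $\Phi-\bar g$ of $z$ in (19) contributes $\preceq h_0\ell^{3/8}=\ell^{-3/8}$.
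- After an integration by parts, the part $\varepsilon^2\Delta c$ of $z$ contributes $\preceq\ell^{-3+3/8}$.
- By (13) and Lemma 2, replacing $\tilde U$ by $\tilde U(\cdot,x_0)$ in $\int\zeta\tilde U\partial_t\bar g$ costs $\preceq\rho\sqrt\varepsilon\,h_0^{-1/2}\preceq\ell^{-1/8}$.

Finally, we replace $\int\zeta\bar g$ by $V$. After an integration by parts in time, (31) and (14) bound the error by $\preceq\ell^{-2/3+3/8}$. This proves (29).

**Third step: the bounds.** Let $\mathcal K(t)=1+\sup_{[0,t]}(\mathcal A+\nu)$. Apply Lemma 2 with $F=\tilde U$. For $h_0\le h\le b-1$,
$$|V(t)-V(s)|\lesssim h\,\mathcal K(t)\mathbf 1_{\{h>h_0\}}+\Big(\frac{\mathcal K(t)(t-s)(\nu(t)-\nu(s))}h\Big)^{1/2}.$$
Choose $h^3=\max\big(h_0^3,\,(t-s)(\nu(t)-\nu(s))/\mathcal K(t)\big)$, which is bounded. We get
$$|V(t)-V(s)|\lesssim\mathcal K(t)^{2/3}\big((t-s)(\nu(t)-\nu(s))\big)^{1/3}.$$
Summing over a partition and using the Cauchy–Schwarz inequality gives $[V]_{s,t}\lesssim(t-s)^{1/3}\mathcal K(t)$.

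By (29) and the Young inequality (36),
$$\mathcal K(t)\le C\mathcal K(s)+C(t-s)^{1/3}\mathcal K(t).$$
Iterating on intervals of a fixed small length gives (30). ∎

## 5. Proof of Theorem 1 – Asymptotics $\varepsilon\to0$

### 5.1. The evolution of one droplet

Set $v_i^\varepsilon(t)=\mathcal V[v_i,\tilde U(\cdot,x_i)](t)$.

**Proposition 9.** *We have*
$$\sup_i\sup_{t\le T_\varepsilon}\int\zeta_i\,\big|\chi(t)-\mathbf 1_{B(x_i,r(v_i^\varepsilon(t)))}\big|\to0.$$

*Proof.* Take any sequence $\varepsilon\to0$ and any indices $i=i(\varepsilon)$. It suffices to prove convergence along a subsequence. Translate $x_i$ to the origin and assume that $T_\varepsilon\to T'$ and $v_i\to v_0$. Extend $c,\tilde U,V,\mathcal A,\nu$ as constants in time after $T_\varepsilon$, and extend $w$ by zero.

**First step: compactness.** By (A3) and (A4), $\mathcal A(0)\to4\pi\sigma r(v_0)^2$ and $V(0)\to v_0$.

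By (13) and (30), we may assume that $\tilde U(\cdot,0)$ and $V$ converge uniformly. By Helly's theorem, we may assume that $\nu$ converges pointwise. Then $\mathcal A$ converges pointwise by (29). In this proof we denote the limits by $U,V,\nu,\mathcal A$. By Appendix A,
$$\mathcal A(t)+\nu(t)=4\pi\sigma r(v_0)^2+\int_0^tU\,dV.\tag{32}$$

By (6) and (30), $g(c)$ is bounded in $BV_{loc}$ and $c-g(c)\to0$ in $L^2_{loc}$, uniformly in time. By (1), $c$ is equicontinuous with values in $H^{-1}_{loc}$. We may therefore assume that $c(t)\to\mathbf 1_{E_t}$ in $L^2_{loc}$, uniformly in $t$. The set $E_0$ is the centered ball of volume $v_0$. Put
$$v(t)=|E_t|\le V(t),\qquad r(t)=r(v(t)),\qquad Z=V-v,\qquad\delta=\mathcal A-4\pi\sigma r^2.$$
By lower semicontinuity and the isoperimetric inequality,
$$0\le\mathcal A-\sigma\operatorname{Per}(E_t)\le\delta.$$

Let $R$ be the radius of the selected sphere, and let $\hat w=\varphi(|x|/R)\,w$. By (15), the term in $\nabla\hat w$ that contains the derivative of the cutoff has $L^2$ norm $\preceq\ell^{-1/16}$ in space-time. We may thus assume that $\hat w\rightharpoonup\bar w$ in $L^2(0,T;\dot H^1)$. Then
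$$\partial_t\mathbf 1_{E_t}=\Delta\bar w\qquad\text{on }(0,T')\times\mathbb R^3.$$

Set
$$D(t)=\liminf\|\nabla\hat w(t)\|_2^2,\qquad n(t)=\nu(t)-\int_0^t\|\nabla\bar w\|_2^2.$$
By Fatou's lemma, $\int_s^tD\le\nu(t)-\nu(s)$. By weak lower semicontinuity, $n$ is nondecreasing.

**Second step: the velocity lives on the interface.** By (13), we may assume that $\nabla\tilde U(t)\to0$ locally uniformly for almost every $t<T'$. For almost every such $t$, apply Theorem 4 along a subsequence realizing $D(t)$. We obtain a measure $\mu_t$ as in Proposition 5. Its mass is at most $\mathcal A(t)$, and its potential has Dirichlet energy at most $D(t)$. Let $\Sigma_t$ be its support and $k(t)=\operatorname{cap}\Sigma_t$.

We claim that $\bar w(t)$ is harmonic outside $\Sigma_t$ for almost every $t$. Let $\phi$ be a test function supported in a ball. The function $t\mapsto\int_{E_t}\phi$ is absolutely continuous. It equals $0$ or $\int\phi$ whenever the ball does not meet $\Sigma_t$. Its derivative $-\int\nabla\bar w\cdot\nabla\phi$ vanishes almost everywhere on these two level sets. A countable dense family of balls and test functions proves the claim.

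Let $\varphi_\varrho=\varphi(|x|/\varrho)$, and let $\phi\in C_c^\infty$ equal $1$ near $\Sigma_t$. By the claim,
$$\frac d{dt}\int_{E_t}\varphi_\varrho=-\int\nabla\bar w\cdot\nabla(\varphi_\varrho\phi).$$
Sobolev's inequality gives $\|\nabla(\varphi_\varrho\phi)\|_2\lesssim\|\nabla\phi\|_2$. By (9), the derivative is therefore dominated by $C(1+D)^{1/2}\|\nabla\bar w\|_2$, which is integrable. Letting $\varrho\to\infty$, we find that $v$ is absolutely continuous and
$$\dot v=-\int\nabla\bar w\cdot\nabla\phi,\qquad\dot v^2\le k\,\|\nabla\bar w\|_2^2.\tag{33}$$

**Third step: mass at infinity.** Apply Lemma 2 on $\Omega\setminus B(0,\varrho)$, with $F=\tilde U$ and a fixed $h>0$. As $\varepsilon\to0$,
$$\limsup P_h(t)\le2\big(\mathcal A(t)-\sigma\operatorname{Per}(E_t;B(0,\varrho-h))\big).$$
The upper limit of the dissipation in the $h$-neighborhood of this set, during $[s,t]$, is at most
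$$\nu(t)-\nu(s)-\int_s^t\!\!\int_{B(0,\varrho-h)}|\nabla\bar w|^2.$$
Let $\varrho\to\infty$ and optimize in $h$. For $s<t<T'$ we obtain
$$|Z(t)-Z(s)|\lesssim\big(\sup_{[s,t]}\delta\big)^{2/3}\big((t-s)(n(t)-n(s))\big)^{1/3}.\tag{34}$$
The same argument on all of $\Omega$ gives (34) with $(V,\mathcal A,\nu)$ in place of $(Z,\delta,n)$.

**Fourth step: before extinction.** Let $t_1<T'$ be such that $v>0$ on $[0,t_1]$, and set $q=U-2\sigma/r$. Since $\frac d{dt}(4\pi\sigma r^2)=2\sigma\dot v/r$, identity (32) reads
$$\delta(t)+\nu(t)=\int_0^tq\dot v+\int_0^tU\,dZ.\tag{35}$$
By (33) and (10),
$$q\dot v\le\tfrac12\|\nabla\bar w\|_2^2+\tfrac12D+C\delta,$$
where $C$ depends on $t_1$. On the other hand,
$$\nu(t)\ge\tfrac12\int_0^t\big(\|\nabla\bar w\|_2^2+D\big)+\tfrac12n(t).$$
Therefore
$$\delta(t)+\tfrac12n(t)\le C\int_0^t\delta+\int_0^tU\,dZ.$$
By (34) and Lemma 10, $\delta=n=Z=0$ on $[0,t_1]$.

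It follows that $E_t$ is a ball $B(y(t),r(t))$. For almost every $t$ we have $\Sigma_t=\partial E_t$ and $k=4\pi r$. Now (35) and (10) give
$$kq^2\le D\le\dot\nu=\|\nabla\bar w\|_2^2=q\dot v.$$
By approximation, the identity in (33) holds with $\phi=\min(1,r/|x-y|)$. Thus
$$\|\nabla(\bar w+q\phi)\|_2^2=q\dot v-2q\dot v+kq^2\le0.$$
So $\bar w=-q\phi$ and $\partial_t\mathbf 1_{E_t}=(q/r)\,\mathcal H^2|_{\partial E_t}$. Taking the mass and the first moment, we get $\dot v=4\pi rq$ and $y(t)=0$. This is (3).

**Fifth step: after extinction.** Suppose that $v$ first vanishes at $t_*<T'$. If $t_*>0$, the previous step gives $\mathcal A(s)\to0$ and $V(s)\to0$ as $s\uparrow t_*$. If $t_*=0$, then $\mathcal A(0)=V(0)=0$. In both cases (32) yields
$$\mathcal A(t)+\nu(t)-\nu(t_*)\le\int_{t_*}^tU\,dV\qquad(t_*\le t<T').$$
By the third step and Lemma 10, $V=0$ after $t_*$.

By continuity, on all of $[0,T']$ we have $V=v=\mathcal V[v_0,U]$ and $E_t=B(0,r(t))$. We know that $\chi\to\mathbf 1_{E_t}$ in $L^1_{loc}$ and $\int\zeta_i\chi\to|E_t|$, uniformly in time. Together with Lemma 11, this proves the proposition. ∎

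### 5.2. End of the proof

For a remainder weight, (A4) gives $\mathcal A(0)+V(0)=o(N)$. By Proposition 8,
$$\mathcal A+\nu+\int\zeta'_{x_0}\chi=o(N),$$
uniformly in $x_0$ and $t\le T_\varepsilon$. With Proposition 9, this gives $M=M^*+o(1)$ uniformly, where
$$M^*(t,x)=\varepsilon^{-1}\sum_i\eta_\rho(x-x_i)\big(v_i^\varepsilon(t)-v_i\big).$$

Set $U^*=U_0-\mathcal TM^*$. Since $\partial_tM^*$ is bounded, $U^*$ is uniformly Hölder continuous in time and $|\nabla U^*|\lesssim\sqrt\varepsilon$.

Apply (17) to $M-M^*$, for which $\omega(s)\le\min(o(1),Cs^{2/3})$. We find
$$\|\tilde U-U^*\|_*+\varepsilon^{-1/2}\|\nabla(\tilde U-U^*)\|_*\to0.$$
By equicontinuity in time, $\tilde U-U^*\to0$ uniformly.

**Removing the stopping time.** Let $C_0$ denote constants that do not depend on $K_*$. If $|x-x_i|\le\rho$, then $\tilde U(t,x_i)=U^*(t,x)+o(1)$. So (3) and (A1) give
$$\partial_tU^*-\varepsilon^{-1}\Delta U^*+\alpha U^*=\beta+o(1),\qquad\alpha\ge0,\quad0\le\beta\le C_0.$$
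The maximum principle yields $|U^*|+|\tilde U|\le C_0$. Hence $v_i^\varepsilon+|\dot v_i^\varepsilon|\le C_0$ and $|\partial_tM^*|\le C_0$. It follows that $\|\nabla\tilde U\|_*\le C_0\sqrt\varepsilon$.

For a droplet weight, $V-v_i^\varepsilon$ tends to zero uniformly and has bounded $\frac32$-variation. By (29) and Appendix A,
$$\mathcal A(t)+\nu(t)=4\pi\sigma r_i^2+\int_0^t\tilde U(\cdot,x_i)\,\dot v_i^\varepsilon+o(1)\le C_0.$$
Sum over the droplet weights meeting $B(x_0,\rho)$, and add the remainder weight. Then use
$$e\le2\hat e+\varepsilon\tilde U^2,\qquad c^2\le2\chi+C_0\varepsilon e,\qquad u=w+\tilde U.$$
We obtain $K\le C_0$ on $[0,T_\varepsilon]$ for small $\varepsilon$. If $K_*$ was chosen larger than this $C_0$, then $T_\varepsilon=T$.

**Identifying the limit.** The functions $U^*(t,X/\sqrt\varepsilon)$ are bounded and equicontinuous. Let $U$ be a locally uniform subsequential limit. By Lemma 11,
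$$v_i^\varepsilon-\mathcal V[v_i,U(\cdot,X_i)]\to0$$
uniformly for $|X_i|\le\Lambda$. The same lemma shows that $\mathcal V[v,U(\cdot,X)](t)$ is continuous in $(X,v)$.

By (A2), $M^*(t,X/\sqrt\varepsilon)$ therefore converges to $m(t)-m(0)$ in the sense of distributions. So $U$ solves (4). It is unique by Lemma 11, and the whole family converges.

Assertion 1 follows from Proposition 9 and (6). Assertion 2 follows from these and the bound for the remainder weights. Finally, by (15), the mean square of $w$ on $(0,T)\times B(x,\rho)$ is $\preceq\ell^{-9/8}$. This gives assertion 3. ∎

## 6. Two examples

Given centers $x_i$ and radii $r_i\le r_*-1$, set
$$c_i(x)=\frac{\varphi(|x-x_i|-r_*+1)}{1+\exp\big((\sqrt{|x-x_i|^2+\varepsilon^2}-r_i)/\varepsilon\big)},\qquad c_0=\varepsilon U_0+1-\prod_i(1-c_i).$$
The logistic function is the optimal profile for $W$, so (A3) holds for separated centers.

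### 6.1. Boxes smaller than the screening length

Place the centers on $\ell\mathbb Z^3$, and take $L\in\ell\mathbb N$ with $L\sqrt\varepsilon\to0$. Suppose that the empirical distribution of the volumes in one period converges to $f$. Then (A1)–(A4) hold with $\mathcal Z=\emptyset$ and $f_0=dX\otimes f$. The limit is the classical Lifshitz–Slyozov system, however the sizes are arranged in the box.

### 6.2. Random droplets

Let $10\rho\le L\le\varepsilon^{-j}$ for some fixed $j$. Draw $(x_i,v_i)$ on the torus from a Poisson process of intensity $\varepsilon\,dx\otimes f(dv)$, where $f$ is a finite measure with compact support. By union bounds, the following hold with probability tending to one.

- Each ball of radius $\rho$ contains $O(N)$ centers.
- Each ball of radius $4\ell/\lambda$ contains $O(1)$ centers, since the expected number is $O(\lambda^{-3})$.
- No ball of radius $2\rho$ contains $\lambda$ disjoint pairs of centers at distance less than $2\ell/\lambda$. Indeed, in a given ball the probability of $k$ such pairs is at most $C^k/k!$.

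Remove from the list every center that has a neighbor closer than $2\ell/\lambda$, and put its ball $B(x_i,r_*)$ into $\mathcal Z$. The datum $c_0$ is not changed. Each ball of radius $\rho$ loses $O(\lambda)=o(N)$ centers, so (A1), (A3) and (A4) hold.

Chebyshev's inequality gives (A2) in probability, with $f_0=dX\otimes f$. The conclusions of Theorem 1 therefore hold in probability, although some droplets may overlap initially.

## Appendix A. Auxiliary technical lemmas

We use two classical facts.

First, on a bounded interval, $H^{3/5}$ embeds into $C^{1/10}$ and into the space of functions of finite $\frac53$-variation [FV, Theorem 2].

Second, let $U$ and $V$ be continuous, with finite $q_1$- and $q_2$-variation, where $1/q_1+1/q_2>1$. Then $\int U\,dV$ exists and, by [Yo],
$$\Big|\int_s^tU\,dV\Big|\le C\big(\|U\|_\infty+\|U\|_{q_1\text{-var}}\big)\|V\|_{q_2\text{-var};[s,t]}.\tag{36}$$
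We take $q_1=\frac53$ and $q_2=\frac32$. By interpolation with slightly larger exponents, these integrals are continuous under uniform convergence with bounded variations.

**Lemma 10.** *On $[t_0,t_1]$, let $U$ be continuous with finite $\frac53$-variation. Let $a\ge0$ be bounded and measurable, $n$ nondecreasing and $Z$ continuous. Assume that, for $s\le t$,*
$$|Z(t)-Z(s)|\le C\big(\sup_{[s,t]}a\big)^{2/3}\big((t-s)(n(t)-n(s))\big)^{1/3},$$
$$a(t)+n(t)-n(t_0)\le C\int_{t_0}^ta+C\Big|\int_{t_0}^tU\,dZ\Big|.$$
*Then $a=0$, and $n$ and $Z$ are constant.*

*Proof.* Let $\mathcal K$ be the supremum of $a+n-n(t_0)$ on $[t_0,t_0+\tau]$. The first assumption gives $[Z]_{t_0,t_0+\tau}\le C\tau^{1/3}\mathcal K$. By (36), $\mathcal K\le C(\tau+\tau^{1/3})\mathcal K$. So $\mathcal K=0$ for a fixed small $\tau$, and we iterate. ∎

The next lemma is close to the stability estimates for characteristics in [NP].

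**Lemma 11.** *Let $U_1,U_2$ be continuous on $[0,T]$, with $|U_j|\le K$ and $0\le v_j^0\le K$. The functions $v_j=\mathcal V[v_j^0,U_j]$ are bounded and Lipschitz, with constants depending only on $K$ and $T$. Moreover,*
$$\int_0^t|\dot v_1-\dot v_2|\le C_{K,T}\,d(t),\qquad d(t)=|v_1^0-v_2^0|+\int_0^t|U_1-U_2|.$$
*In particular, (4) has at most one solution.*

*Proof.* Before extinction, $\dot r=U/r-2\sigma/r^2$. Hence $\frac d{dt}r^2\le2K$, which gives the first claims. Also $\sigma r^{-2}\le C-\dot r$, so $r^{-2}$ has a bounded integral over the lifetime within $[0,T]$.

While both volumes are positive,
$$|\dot v_1-\dot v_2|\le C|U_1-U_2|+C\,r(v_1)^{-2}|v_1-v_2|.$$
Gronwall's lemma gives the estimate up to the first extinction. At that time the other volume is at most $Cd(t)$. If $d(t)$ is small, this volume is nonincreasing afterwards, so its remaining variation is at most $Cd(t)$. If $d(t)$ is not small, the Lipschitz bounds suffice.

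Now let $U_1,U_2$ solve (4), and let $d(t)=\sup_X\int_0^t|U_1-U_2|$. Duhamel's formula gives
$$U_1(t)-U_2(t)=-\int_0^t\exp(s\Delta)\,\partial_t(m_1-m_2)(t-s)\,ds.$$
Since the $X$-marginal of $f_0$ has a bounded density, the first part yields $d(t)\le C\int_0^td$. Thus $d=0$. ∎

## Appendix B. Proof of a selection lemma

The following is a version of the covering lemma of [Hi] for spheres. It controls all widths of the corridor at once.

**Lemma 12.** *Let $\varpi$ be a positive measure of finite mass $|\varpi|$ on $B(x_0,4R_0)$. There is $R\in[2R_0,3R_0]$ such that $\varpi(S_d)\le12\,|\varpi|\,d/R_0$ for all $0<d\le R_0$.*

*Proof.* Let $\tilde\varpi$ be the image of $\varpi$ under $x\mapsto|x-x_0|$. Suppose that the claim fails. Then each $R\in[2R_0,3R_0]$ is the center of an open interval $I$ with $\tilde\varpi(I)>6|\varpi|\,|I|/R_0$.

By compactness and Vitali's lemma, there are finitely many disjoint such intervals whose triples cover $[2R_0,3R_0]$. Their total length is at least $R_0/3$. Their total $\tilde\varpi$-measure therefore exceeds $2|\varpi|$, which is impossible. ∎

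## References

[ABC] N. Alikakos, P. Bates, X. Chen, Convergence of the Cahn–Hilliard equation to the Hele-Shaw model, *Arch. Ration. Mech. Anal.* 128 (1994).

[AF] N. Alikakos, G. Fusco, Ostwald ripening for dilute systems under quasistationary dynamics, *Comm. Math. Phys.* 238 (2003).

[AFK] N. Alikakos, G. Fusco, G. Karali, Continuum limits of particles interacting via diffusion, *Abstr. Appl. Anal.* (2004).

[Al] W. Allard, On the first variation of a varifold, *Ann. of Math.* 95 (1972).

[Ch] X. Chen, Global asymptotic limit of solutions of the Cahn–Hilliard equation, *J. Differential Geom.* 44 (1996).

[FHLS] J. Fischer, S. Hensel, T. Laux, T. Simon, A weak-strong uniqueness principle for the Mullins–Sekerka equation, arXiv:2404.02682.

[FMP] N. Fusco, F. Maggi, A. Pratelli, The sharp quantitative isoperimetric inequality, *Ann. of Math.* 168 (2008).

[Fu] B. Fuglede, Stability in the isoperimetric problem for convex or nearly spherical domains in $\mathbb R^n$, *Trans. Amer. Math. Soc.* 314 (1989).

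[FV] P. Friz, N. Victoir, A variation embedding theorem and applications, *J. Funct. Anal.* 239 (2006).

[Hi] M. Hillairet, On the homogenization of the Stokes problem in a perforated domain, *Arch. Ration. Mech. Anal.* 230 (2018).

[HS] S. Hensel, K. Stinson, Weak solutions of Mullins–Sekerka flow as a Hilbert space gradient flow, *Arch. Ration. Mech. Anal.* 248 (2024).

[KO] R. Kohn, F. Otto, Upper bounds on coarsening rates, *Comm. Math. Phys.* 229 (2002).

[Le] N. Q. Le, A Gamma-convergence approach to the Cahn–Hilliard equation, *Calc. Var.* 32 (2008).

[LS] I. Lifshitz, V. Slyozov, The kinetics of precipitation from supersaturated solid solutions, *J. Phys. Chem. Solids* 19 (1961).

[Mo1] L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, *Comm. Pure Appl. Math.* 38 (1985).

[Mo2] L. Modica, The gradient theory of phase transitions and the minimal interface criterion, *Arch. Ration. Mech. Anal.* 98 (1987).

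[MZ] N. Meyers, W. Ziemer, Integral inequalities of Poincaré and Wirtinger type for BV functions, *Amer. J. Math.* 99 (1977).

[Ni] B. Niethammer, Derivation of the LSW-theory for Ostwald ripening by homogenization methods, *Arch. Ration. Mech. Anal.* 147 (1999).

[NO] B. Niethammer, F. Otto, Ostwald ripening: the screening length revisited, *Calc. Var.* 13 (2001).

[NP] B. Niethammer, R. Pego, On the initial-value problem in the Lifshitz–Slyozov–Wagner theory of Ostwald ripening, *SIAM J. Math. Anal.* 31 (2000).

[NV] B. Niethammer, J. Velázquez, Homogenization in coarsening systems I, II, *Math. Models Methods Appl. Sci.* 14 (2004).

[Pe] R. Pego, Front migration in the nonlinear Cahn–Hilliard equation, *Proc. Roy. Soc. London A* 422 (1989).

[Sc] R. Schätzle, Hypersurfaces with mean curvature given by an ambient Sobolev function, *J. Differential Geom.* 58 (2001).

[SS] E. Sandier, S. Serfaty, Gamma-convergence of gradient flows with applications to Ginzburg–Landau, *Comm. Pure Appl. Math.* 57 (2004).

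[To] Y. Tonegawa, A diffused interface whose chemical potential lies in a Sobolev space, *Ann. Sc. Norm. Super. Pisa Cl. Sci.* (5) 4 (2005).

[Wa] C. Wagner, Theorie der Alterung von Niederschlägen durch Umlösen, *Z. Elektrochem.* 65 (1961).

[Yo] L. C. Young, An inequality of the Hölder type, connected with Stieltjes integration, *Acta Math.* 67 (1936).
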